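\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\tg}{\tilde g}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\title{Taub-Bolt and Taub-NUT singularities of the Ricci flow on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper shows that the Taub-Bolt, Taub-NUT and Euclidean Schwarzschild metrics are infinite-time singularity models of both ancient and immortal Ricci flows on closed four-manifolds. For Taub-NUT, the singularities form from an open set of initial metrics.
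\end{abstract}
\maketitle

\section{Introduction}

A Ricci flow is a family of Riemannian metrics solving
\begin{equation}\label{RF}
\partial_t g(t)=-2\Ric(g(t)).
\end{equation}
It is ancient if it exists for all sufficiently negative times, and immortal if it exists for all sufficiently positive times. Every Ricci flat metric is a stationary solution. This paper concerns three complete Ricci flat four-manifolds: Taub-Bolt \cite{Page}, Taub-NUT and Euclidean Schwarzschild. We call them the instantons. They are ALF, so at infinity each resembles a circle bundle over $\R^3$ with fibres of constant length.

Hughes \cite{Hug1} constructed an ancient flow emerging from Taub-Bolt, and Takahashi \cite{Tak} one emerging from Schwarzschild. These flows are non-compact, and one would like to know whether the instantons are ever seen by the Ricci flow on a closed manifold. Perelman's non-collapsing theorem \cite{Per} prevents them from modelling a finite-time singularity. Kim and Ozuch \cite{KO} describe it as a folklore expectation that ALF Ricci flat metrics do arise as singularity models at infinite time. Our main result confirms this for all three instantons, in both directions of time.

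\begin{theorem}\label{main}
Each of Taub-Bolt, Taub-NUT and Schwarzschild is a pointed limit, as $t\to+\infty$, of an immortal Ricci flow on a closed four-manifold. Each is also a pointed limit, as $t\to-\infty$, of an ancient Ricci flow on a closed four-manifold.
\end{theorem}

In fact any finite collection of instantons of total charge zero can be made to appear in one flow. Scale each instanton so that its circle at infinity has length $8\pi$, and call the degree of its circle bundle at infinity its charge. The charge is $0$ for Schwarzschild, and $\pm1$, according to orientation, for the other two. Let $X$ be a closed connected oriented three-manifold, let $p_1,\dots,p_k\in X$ be distinct, $k\geq1$, and let $N_1,\dots,N_k$ be instantons whose charges add up to zero. There is a circle bundle over $X\setminus\{p_1,\dots,p_k\}$ whose degree around $p_j$ is the charge of $N_j$. Choose one, and fill in its $j$-th end with $N_j$. This gives a closed four-manifold $M$.

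\begin{theorem}\label{glue}
Suppose $X$ has a metric $g_X$ of constant sectional curvature $\kappa=\pm1$. Then $M$ carries a Ricci flow $g(t)$, ancient if $\kappa=1$ and immortal if $\kappa=-1$, with the following behaviour as $|t|\to\infty$.
\begin{enumerate}[i)]
\item $(M,g(t)/4|t|)$ converges to $(X,g_X)$ in the Gromov--Hausdorff sense.
\item There are points $\hat p_j(t)\in M$ such that $(M,g(t),\hat p_j(t))$ converges to $N_j$ in the smooth pointed sense.
\item Based at points whose distance from all the $\hat p_j(t)$ tends to infinity, $(M,g(t))$ converges smoothly to the flat $\R^3\times S^1$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} follows by taking two copies of an instanton with opposite charges. No rescaling is made in ii) and iii). Thus $\sup|\Ric|\to0$, while $\sup|\Rm|$ tends to a positive constant. In particular, the immortal flows are of Type IIb in Hamilton's terminology.

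Taub-Bolt and Schwarzschild are linearly unstable \cite{BO,Hug1,Tak}, and we reach them by choosing the initial metric carefully. For Taub-NUT no such choice is needed.

\begin{theorem}\label{stable}
Suppose $X$ is hyperbolic and every $N_j$ is Taub-NUT. Among all smooth metrics on $M$ there is a non-empty $C^3$-open set whose Ricci flows are immortal and, after a constant parabolic rescaling, satisfy i)--iii).
\end{theorem}

No symmetry is assumed in Theorem \ref{stable}. So these singularities cannot be removed by perturbing the initial metric, and a description of the long-time behaviour of generic four-dimensional Ricci flows has to include them. The ancient flows exist on familiar manifolds.

\begin{corollary}\label{top}
There is a closed ancient Ricci flow emerging from Taub-Bolt, in the sense of ii), on $\CP^2$, and more generally on $p\,\CP^2\#q\,\overline{\CP}{}^2$ whenever $p+q\geq1$, $p\leq2q+1$ and $q\leq2p+1$. There is one emerging from Schwarzschild on $S^4$, and one emerging from Taub-NUT on $\#l(S^2\times S^2)$ for every $l\geq0$.
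\end{corollary}

The closest earlier results concern ALE metrics. Brendle and Kapouleas \cite{BK} constructed an ancient flow by gluing Eguchi-Hanson metrics into a flat orbifold. Deruelle and Ozuch \cite{DO} constructed non-collapsed ancient and immortal flows which converge to Einstein orbifolds and bubble off hyperk\"ahler ALE metrics. Their examples already include ancient flows on $\#l(S^2\times S^2)$, where positive Einstein metrics have now also been found \cite{BL,CS}. In \cite{BK,DO} the bubbles are linearly stable.

On the ALF side, Di Giovanni \cite{DG} proved convergence to Taub-NUT for a class of symmetric flows on $\R^4$. Foscolo \cite{Fos} glued hyperk\"ahler ALF spaces into a circle bundle over a flat three-orbifold to obtain collapsing K3 metrics, and our approximate solution is a parabolic relative of his. The geometry found in \cite{GW} suggests that Taub-NUT should also appear along the K\"ahler-Ricci flow on elliptic surfaces, where the base is two-dimensional. We know of no earlier closed Ricci flow with Taub-Bolt or Schwarzschild as a limit. The Kerr and Chen-Teo metrics are not treated here.

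The main difficulty is that an ALF metric approaches its model only like $r^{-1}$, and its zero modes, which decay like $r^{-2}$, are not integrable. We therefore use energy estimates in place of the weighted H\"older spaces of \cite{BK,DO}. The instantons are allowed to move in $X$, and one indefinite functional $J$ controls both the instantons and the collapsed region. The finitely many growing directions are removed by a Wa\.zewski argument, as in \cite{Sto,Hug2}. Combining modulation, energy estimates and topological shooting is a familiar strategy for solitons; see for example \cite{CMM}.

Section \ref{inst} describes the instantons and Section \ref{lin} studies their Lichnerowicz Laplacians. Section \ref{construct} constructs the flows and proves the results above.

\section{Taub-Bolt, Taub-NUT and Schwarzschild}\label{inst}

All three metrics have the form
\begin{equation}\label{metric}
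g_N=U\gamma+U^{-1}\theta^2,\qquad \gamma=dr^2+(r^2-m^2)g_{S^2},\qquad U=\frac{(r+\mu)^2-n^2}{r^2-m^2},
\end{equation}
for $r>m$. Here $\theta$ is a connection form on a circle bundle over $S^2$ with fibres of length $8\pi$, and $d\theta=2n\,\mathrm{vol}_{S^2}$. The values of $(m,\mu,n)$ are
\[
(\tfrac34,\tfrac54,\pm1)\ \text{ for Taub-Bolt},\qquad(0,1,\pm1)\ \text{ for Taub-NUT},\qquad(1,1,0)\ \text{ for Schwarzschild}.
\]
The charge is $n$. The manifold $N$ is completed at $r=m$ by a two-sphere, the bolt, if $m>0$, and by a point if $m=0$. The fibre rotation, generated by $\partial_\theta$, extends to $N$. The word invariant always refers to this circle action.

Let $y=(y_1,y_2,y_3):N\to\R^3$ be $r$ times the projection to the unit sphere. On invariant functions $\Delta=U^{-1}\Delta_\gamma$, from which one checks that the smooth functions $y_i$ are harmonic.

Set $\rho=1+r$ and $g_\infty=|dy|^2+\theta^2$. We write $O_*(f)$ for a tensor whose $l$-th derivative is $O(f\rho^{-l})$ for every $l$. On $\{r\geq2\}$,
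\[
g_N-g_\infty=O_*(\rho^{-1}),\qquad d\theta=O_*(\rho^{-2}),\qquad\Rm=O_*(\rho^{-3}).
\]
We write $A\lesssim B$ for $A\leq CB$, and $\|\cdot\|$ for the $L^2$ norm.

\section{Linear theory of the instantons}\label{lin}

\subsection{The functional $Q$}
The Lichnerowicz Laplacian of a metric, its quadratic form, and our basic norm are
\begin{gather*}
Lh=\Delta h+2\Rm(h)-\Ric\circ h-h\circ\Ric,\\
Q(h)=\int|\nabla h|^2-2\langle\Rm(h),h\rangle+2\langle\Ric\circ h,h\rangle,\qquad
\|h\|_H^2=\int|\nabla h|^2+\rho^{-2}|h|^2.
\end{gather*}
The associated bilinear form is $Q(h,h')=-\int\langle Lh,h'\rangle$. For $g_N$ we write $L_N$ and $Q_N$.

Let $H$ be the space of symmetric two-tensors on $N$ with finite norm. \emph{We require them to be invariant, unless $N$ is Taub-NUT, in which case no symmetry is imposed.} Compactly supported tensors are dense in $H$. Write $h=h^0+h^\perp$, where $h^0$ is the average of $h$ under the circle action. The Poincar\'e inequality on the circle gives
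\begin{equation}\label{poinc}
\|h^\perp\|\lesssim\|\Lie_{\partial_\theta}h^\perp\|\lesssim\|h^\perp\|_H .
\end{equation}
Hardy's inequality on the end gives
\begin{equation}\label{garding}
\|h\|_H^2\leq C\Big(Q_N(h)+C\int\rho^{-3}|h|^2\Big),
\end{equation}
and the last integral is a compact quadratic form on $H$. Hence $Q_N$ is weakly lower semicontinuous and has finite index, and $L_N:H\to H^*$ is a symmetric Fredholm operator.

On $\{r\geq2\}$, write an invariant tensor in the coframe $dy_i,\theta$. Its components are functions on a domain in $\R^3$, and
\begin{equation}\label{flat}
L_N=\Delta_{\R^3}+O_*(r^{-1})\partial^2+O_*(r^{-2})\partial+O_*(r^{-3}).
\end{equation}
The same expansion holds for the Laplacian on invariant vector fields.

\begin{lemma}\label{decay}
Let $w\in H$ be invariant, with $L_Nw=0$ on $\{r\geq s_0\}$, where $s_0\geq4$. Then $w=O_*(s_0^{1/2}\|w\|_H\,r^{-1})$ on $\{r\geq2s_0\}$, uniformly in $s_0$. Moreover $w=A/r+O_*(r^{-3/2})$ for a constant matrix $A$, and $w=O_*(r^{-2})$ if $A=0$.
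\end{lemma}

\begin{proof}
Interior estimates on dyadic annuli give $w=O_*(\|w\|_Hr^{-1/2})$. By (\ref{flat}), $\Delta_{\R^3}w=O_*(\|w\|_Hr^{-7/2})$. Comparison with the barrier $C\|w\|_H(s_0^{1/2}r^{-1}-r^{-3/2})$, followed by interior estimates, proves the first claim. The expansion is the usual one for the Poisson equation on an exterior domain. If $A=0$ then $\Delta_{\R^3}w=O_*(r^{-9/2})$, and expanding once more gives $w=O_*(r^{-2})$.
\end{proof}

\subsection{The kernel of $L_N$}
Define
\[
\Theta_i=\Lie_{\nabla y_i}g_N=2\nabla^2y_i=O_*(\rho^{-2}),\qquad i=1,2,3.
\]
These tensors are the infinitesimal translations of $N$. Since $g_N$ is Ricci flat and $y_i$ is harmonic, $L_N\Theta_i=0$. They are linearly independent, as otherwise $N$ would split off a line and be flat.

Andersson and Araneda \cite{AA} have proved infinitesimal rigidity for Hermitian ALF instantons. We need the following precise form, and prove it directly by the classical method of stationary perturbations.

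\begin{proposition}\label{kernel}
The kernel of $L_N$ on $H$ is spanned by $\Theta_1,\Theta_2,\Theta_3$. For Taub-NUT, $Q_N\geq0$.
\end{proposition}

\begin{proof}
First let $h$ be an invariant element of the kernel. Its trace and divergence are harmonic and decay, so they vanish by the maximum principle. In the expansion of Lemma \ref{decay}, $\mathrm{div}\,h=0$ forces $A$ to be a multiple of $\theta^2$, and then $\mathrm{tr}\,h=0$ forces $A=0$. So $h=O_*(r^{-2})$, and $h$ solves the linearised Ricci flat equation.

For Taub-NUT, this and (\ref{poinc}) show that the whole kernel lies in $L^2$. The metric is hyperk\"ahler, so $S^2_0T^*N=\Lambda^+\otimes\Lambda^-$ with $\Lambda^+$ spanned by parallel forms. Under this identification $-L_N$ is the Hodge Laplacian on functions and on three copies of $\Lambda^-$. Thus $Q_N\geq0$. The space of $L^2$ harmonic forms on Taub-NUT is one-dimensional \cite{Hit}, so the kernel has dimension at most three.

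Now suppose $m>0$, and set $\Sigma=r^2-m^2$.

\emph{Step 1: reduction to three dimensions.} Away from the bolt, an invariant metric can be written as $V^{-1}\gamma+V\vartheta^2$, with $\gamma$ a metric on $(m,\infty)\times S^2$ and $\vartheta$ a connection form. It is Ricci flat if and only if the following hold \cite{GH}: there is a function $\omega$ with $d\omega=V^2*_\gamma d\vartheta$; the map $(V,\omega)$ is harmonic into the Lorentzian surface with metric $V^{-2}(dV^2-d\omega^2)$; and
\[
\Ric(\gamma)=\tfrac12V^{-2}(dV^2-d\omega^2).
\]
For (\ref{metric}) we have $V=U^{-1}$ and $\omega'=2nV^2/\Sigma$, and a computation gives
\[
V^{-2}(V'^2-\omega'^2)=4u'^2,\qquad u=\tfrac12\log\frac{r-m}{r+m},\qquad u'=\frac m\Sigma .
\]
The function $u$ is $\gamma$-harmonic, so the image of $(V,\omega)$ is a spacelike geodesic with arclength $2u$.

Let $\dot\gamma,\dot V,\dot\omega,\dot\vartheta$ be the variations induced by $h$, with $\dot\omega\to0$ at infinity. They are all $O_*(r^{-2})$. The components of $(\dot V,\dot\omega)$ tangent and normal to the geodesic are
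\[
2f_1=\frac{V'\dot V-\omega'\dot\omega}{V\sqrt{V'^2-\omega'^2}},\qquad f_2=\frac{V'\dot\omega-\omega'\dot V}{V\sqrt{V'^2-\omega'^2}},
\]
and these too are $O_*(r^{-2})$.

Near the bolt, $V$ is comparable to $r-m$ and to the square of the distance to the bolt. Smoothness of $h$ gives $\dot V=O(V)$ and $|\dot\gamma|_\gamma=O(1)$. For every smooth invariant metric, $V^2*_\gamma d\vartheta=\pm*(\partial_\theta^\flat\wedge d\partial_\theta^\flat)$ is smooth on $N$ and vanishes on the bolt. Hence $\dot\omega=\mathrm{const}+O(V)$. It follows that $f_1$ is bounded near the bolt, and so is $f_2$ minus its spherical mean. These bounds also hold for angular derivatives, since we may differentiate $h$ along the rotational Killing fields.

\emph{Step 2: the normal component.} In Fermi coordinates $(x_1,x_2)$ along a spacelike geodesic, the target metric is $\cos^2x_2\,dx_1^2-dx_2^2$. So the linearised equations say that $\Delta_\gamma u=0$ and $\Ric(\gamma)=2du^2$ hold to first order under the variation $(\dot\gamma,\dot u)=(\dot\gamma,f_1)$, and that $f_2$ solves
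\begin{equation}\label{legendre}
(\Sigma f')'+\Delta_{S^2}f-\frac{4m^2}{\Sigma}f=0 .
\end{equation}
The radial solutions of (\ref{legendre}) are spanned by $e^{\pm2u}=1\mp2m/r+\cdots$, so no non-zero radial solution is $O(r^{-2})$. A solution which is bounded near $r=m$ and tends to zero at infinity satisfies $|f|\leq\epsilon e^{-2u}$ for all $\epsilon>0$, by the maximum principle, and so vanishes. Applying these facts to the spherical mean of $f_2$ and to the remainder gives $f_2=0$.

\emph{Step 3: the tangential component.} Define $\Xi_0=\alpha\partial_r+\alpha_T$, with $\alpha_T$ tangent to the spheres, by
\[
2\alpha'=\dot\gamma_{rr},\quad\alpha|_{r=m}=0,\qquad \Sigma\,g_{S^2}(\alpha_T',\cdot)=\dot\gamma(\partial_r,\cdot)-d_{S^2}\alpha,\quad\alpha_T|_{r=\infty}=0 .
\]
Near the bolt, $\alpha=O(\Sigma)$ and $|\alpha_T'|_{S^2}=O(\Sigma^{-1/2})$, so $|\alpha_T|_{S^2}$ is bounded. At infinity, $\alpha=O(1)$ and $|\alpha_T|_{S^2}=O(r^{-1})$. Thus the horizontal lift of $\Xi_0$ is bounded on $N$. By construction,
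\[
\dot\gamma-\Lie_{\Xi_0}\gamma=\Sigma\,S(r)
\]
for a family $S(r)$ of symmetric tensors on $S^2$. Put $f=f_1-\alpha u'$. Both $S$ and $f$ are bounded near $r=m$. At infinity, $S\to0$ and $f=O(r^{-2})$.

For a metric $dr^2+\gamma_r$ whose spheres have shape operator $B$ and Gauss curvature $\mathcal K$, the tangential Ricci endomorphism is $\mathcal K\,\mathrm{Id}-B'-(\mathrm{tr}B)B$. The mixed part of the Ricci tensor is $\mathrm{div}B-d\,\mathrm{tr}B$. Here $B=(r/\Sigma)\mathrm{Id}$, with variation $S'/2$.

The tangential Ricci tensor vanishes to first order. Its trace-free part gives $(\Sigma\mathring S')'=0$, so $\mathring S=S_0+S_1u$ with $S_0,S_1$ independent of $r$. The boundary behaviour forces $\mathring S=0$. Write $S=s\,g_{S^2}$. The mixed equation and the linearisation of $\Delta_\gamma u=0$ become
\[
d_{S^2}s'=-\frac{4m}{\Sigma}\,d_{S^2}f,\qquad(\Sigma f')'+\Delta_{S^2}f+ms'=0 .
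\]
Therefore $f$ minus its spherical mean solves (\ref{legendre}), and vanishes by Step 2. Hence $f$ and $s$ are radial.

The tangential equation now reads $(\Sigma s)''=0$, so $s=C/(r+m)$ by boundedness. Also $\Sigma f'+ms$ is constant, and the constant is zero because $f=O(r^{-2})$. As $f$ is bounded at $r=m$, we get $C=0$. So $s=f=0$.

\emph{Step 4: conclusion.} We have shown that $(\dot\gamma,\dot V,\dot\omega)=\Lie_{\Xi_0}(\gamma,V,\omega)$. Then $\dot\vartheta-\iota_{\Xi_0}d\theta$ is closed, and so equals $df_3$ for a function $f_3$. Its $g_N$-norm is $O(V^{-1/2})$ near the bolt and $O(r^{-2})$ at infinity. So $\Xi=\Xi_0+f_3\partial_\theta$ is a bounded invariant vector field on the complement of the bolt, with $h=\Lie_\Xi g_N$.

Since $h$ is traceless and divergence-free, $\Delta\Xi=0$. The bolt has codimension two, so $\Xi$ extends smoothly across it. By (\ref{flat}), the components of $\Xi$ satisfy $\Delta_{\R^3}\Xi=O(r^{-3})$, and hence converge at infinity. Subtracting a combination of the harmonic fields $\nabla y_i$ and $\partial_\theta$ leaves a harmonic field tending to zero, which vanishes by the maximum principle. Thus $h$ is a combination of the $\Theta_i$.
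\end{proof}

\subsection{Coercivity}
The curvature decays and $Q_N$ has finite index. So the positive $L^2$ spectrum of $L_N$, on our class of tensors, consists of finitely many eigenvalues $\lambda_a$. Let $\psi_a$ be corresponding orthonormal eigentensors. By Agmon's estimate they decay exponentially with all derivatives. For Taub-NUT there are none.

The $\Theta_i$ and $\psi_a$ are real analytic, so they remain independent on $\{r<2\}$. Fix smooth invariant tensors $Z_i$ supported in $\{r<2\}$ with $\int\langle Z_i,\Theta_{i'}\rangle=\delta_{ii'}$ and $\int\langle Z_i,\psi_a\rangle=0$. Define
\[
c_i(h)=\int_N\langle h,Z_i\rangle,\qquad u_a(h)=\int_N\langle h,\psi_a\rangle .
\]

\begin{lemma}\label{coerN}
For every $\eta>0$ there is a $C>0$ such that $\|h\|_H^2\leq C\big(Q_N(h)+\eta|c|^2+C|u|^2\big)$ for all $h\in H$.
\end{lemma}

\begin{proof}
Otherwise there are $h_l$ with $\|h_l\|_H=1$ and $Q_N(h_l)+\eta|c(h_l)|^2+l|u(h_l)|^2\leq1/l$. A weak limit $h$ satisfies $u(h)=0$ and $Q_N(h)+\eta|c(h)|^2\leq0$. By the spectral theorem and density, $Q_N\geq0$ on $\ker u$. So $c(h)=0$, and $h$ minimises $Q_N$ on $\ker u$. As also $Q_N(h,\psi_a)=0$, we have $L_Nh=0$. Proposition \ref{kernel} and $c(h)=0$ give $h=0$. Then (\ref{garding}) implies $\|h_l\|_H\to0$ along a subsequence, a contradiction.
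\end{proof}

\section{Constructing the ancient and immortal solutions}\label{construct}

The two cases are treated together. Time ranges over $\kappa t<0$, $|t|\geq T$, where $T$ is large, and we put
\[
\tau=|t|,\qquad R=2\tau^{1/2}.
\]
Then $R^2g_X$ is a Ricci flow on $X$. Constants are independent of $t$ and $T$. The symbol $o(1)$ denotes a quantity which tends to zero as $T\to\infty$, uniformly in all other variables. The number $T$ is always chosen last. Tensors on $M$ are invariant, unless every $N_j$ is Taub-NUT, in which case they are arbitrary.

Subsections \ref{ground} and \ref{deT} define an approximate solution and the equation for the error $h$. Subsection \ref{est} proves estimates at a fixed time. Subsections \ref{H1} and \ref{Cl} show that $h$ stays small until the functional $J$ becomes too negative. The remaining subsections choose the data so that this never happens.

\subsection{The groundwork}\label{ground}
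Fix a small $d_0>0$, so that the balls $B(p_j,5d_0)$ are embedded and disjoint. On each take oriented normal coordinates $x$, and put $d=|x|$. Let $P$ be the chosen circle bundle. Give it a connection form $\theta$, with fibres of length $8\pi$, which agrees over the $j$-th ball with that of $N_j$.

At time $t$ we glue in $N_j$ by setting $y=Rx$, so that $r=Rd$. Let $\zeta=\zeta(r)$ be a cut-off equal to $0$ for $r\leq2$, and to $1$ for $r\geq3$ and outside the balls. Let $\chi=\chi(d)$ equal $1$ for $d\leq d_0$, and $0$ for $d\geq2d_0$ and outside the balls. We identify the glued manifolds at different times with one manifold $M$ by flowing along the vector field which is $\partial_t$ on $P\cap\{r\geq3\}$ and $\partial_t+\frac{\zeta}{2t}r\partial_r$ on $N_j$. Extend $\rho$ smoothly from $\{d\leq2d_0\}$ to $M$, keeping it invariant and comparable to $R$, with bounded gradient.

Fix $\sigma\in(0,\frac14]$ and set $\delta(t)=T^{-1/4}(\tau/T)^{-\sigma}$. Note that $\tau^{-1/4}\leq\delta$.

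\begin{definition}\label{outer}
An outer flow is a Ricci flow $R^2G(t)+e^{2\phi(t)}\theta_0^2$ on $X\times S^1$, where $\theta_0$ is the length element of a circle of length $8\pi$, such that for fixed constants $C_l$,
\[
\|G-g_X\|_{C^l}+\|\phi\|_{C^l}\leq C_lT^{-1/4},\qquad\|d\phi\|_{C^l}+\tau\|\partial_tG\|_{C^l}+\tau\|\partial_t\phi\|_{C^l}\leq C_l\,\delta(t).
\]
\end{definition}

Theorem \ref{glue} uses only $G=g_X$, $\phi=0$. The general case is needed for Theorem \ref{stable}.

The positions of the instantons are described by $\xi=(\xi_1,\dots,\xi_k)\in(\R^3)^k$, with $|\xi|\leq T^{-1/10}$. Let $p_j(\xi)$ be the point with coordinates $x=\xi_j$, and put $\ell_j=e^{\phi(p_j(\xi),t)}=1+o(1)$. Apply Gram--Schmidt to the coordinate frame at $p_j(\xi)$, using the metric $\ell_j^{-2}G(t)$. With this frame, the exponential map of $G(t)$ at $p_j(\xi)$ defines a map on the $j$-th coordinate ball which is $o(1)$-close to the identity in every $C^l$. Cut these maps off to the identity between $d=3d_0$ and $d=4d_0$. This gives a diffeomorphism $\Phi=\Phi_{t,\xi}$ of $X$, with $\Phi^*G=\ell_j^2(|dx|^2+O(d^2))$ near $p_j$.

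We now drop the index $j$ and define
\[
\hat g=R^2\Phi^*G+e^{2\phi\circ\Phi}\theta^2,\qquad
\tg(t,\xi)=\zeta\hat g+\chi\ell^2(g_N-\zeta g_\infty).
\]
Thus $\tg=\ell^2g_N$ where $r\leq2$, and $\tg=\hat g$ away from the balls. From now on norms, $L$ and $Q$ refer to $\tg$. With $\bar g=R^2g_X+\theta^2$ and
\[
\beta=\delta\rho/R+\rho^2/\tau,
\]
the definitions give
\begin{equation}\label{compare}
\begin{gathered}
\tg=\ell^2g_N+O_*(\beta)\ \text{ on }\{d\leq2d_0\},\qquad\tg=\bar g+O_*(o(1)+\rho^{-1})\ \text{ on }\{r\geq2\},\\
\partial_t\tg=O_*(\tau^{-1}),\qquad\partial_\xi\tg=O_*(1).
\end{gathered}
\end{equation}
In particular $\tg$ has uniformly bounded geometry, and (\ref{poinc}) holds on $M$.

From now on $i$ runs over all $3k$ translations, and $a$ over the unstable modes of all the $N_j$. Let $V_0=(d\Phi)^{-1}\partial_t\Phi$ and $V_i=(d\Phi)^{-1}\partial_{\xi_i}\Phi$. The field $V_0$ vanishes at the $p_j$ and is $O(\delta/\tau)$ in $C^l(X)$. The field $V_i$ is supported in the corresponding ball, is bounded in $C^l(X)$, and equals $\partial_{x_i}+o(1)$ at its centre. Lifting vector fields horizontally, define
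\[
Y_0=\zeta V_0=O_*(\delta\rho/\tau),\qquad Y_i=\zeta R^{-1}V_i+\chi(\nabla^{g_N}y_i-\zeta\partial_{y_i})=O_*(1),
\]
and
\[
E=-2\Ric(\tg)+\Lie_{Y_0}\tg-\partial_t\tg,\qquad\Omega_i=\Lie_{Y_i}\tg-R^{-1}\partial_{\xi_i}\tg .
\]

\begin{lemma}\label{errors}
We have $|\Rm(\tg)|\lesssim\rho^{-3}+\tau^{-1}$, and
\[
E=O_*(\beta\rho^{-3}),\qquad\Omega_i-\chi\Theta_i=O_*\big(o(1)\rho^{-2}+(R\rho)^{-1}\big).
\]
Consequently $\|E\|\lesssim\|\beta\rho^{-3}\|\lesssim\delta\tau^{-1/2}$ and $\|\Omega_i-\chi\Theta_i\|=o(1)$.
\end{lemma}

\begin{proof}
Where $r\leq3$ the pointwise claims follow from (\ref{compare}). Suppose $r\geq3$, and put $A=g_N-g_\infty$, so that $\tg=\hat g+\chi\ell^2A$. Let $\Ric^0$ be the Ricci tensor which $\hat g$ would have if $\theta$ were closed.

In the coframe $dy_i,\theta$, the curvature of an invariant metric is a universal expression in its component matrix and $d\theta$. Every term contains two derivatives, if $d\theta$ is counted as one. Where $\chi=1$ the matrix is $\ell^2(\mathrm{Id}+A+B)$, with $A=O_*(\rho^{-1})$ and $B=O_*(\beta)$. Discarding $B$ gives $\Ric(g_N)=0$. Discarding $A$ and $d\theta$ gives $\Ric^0$. Discarding all three gives zero. So $\Ric(\tg)-\Ric^0$ consists of mixed terms, and is $O_*(\beta\rho^{-3})$. Where $\chi\neq1$, the terms involving $\chi A$ or $d\theta$ are $O_*(R^{-3})$, which is the same bound. The same argument for the full curvature tensor bounds $\Rm(\tg)$.

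As the outer flow is a Ricci flow,
\[
\partial_t\hat g=-2\Ric^0+\Lie_{Y_0}\hat g+O_*(\tau^{-1}\rho^{-1}),
\]
where the last term comes from $\iota_{Y_0}d\theta$. Both $\partial_t$ and $\Lie_{Y_0}$ of $\chi\ell^2A$ are $O_*(\tau^{-1}\rho^{-1})$. Since $\tau^{-1}\rho^{-1}\leq\beta\rho^{-3}$, the estimate for $E$ follows.

Next write $V=R^{-1}V_i$ and $V'=\nabla^{g_N}y_i-\partial_{y_i}=O_*(\rho^{-1})$. We have $\Lie_V\hat g-R^{-1}\partial_{\xi_i}\hat g=2e^{2\phi\circ\Phi}\theta\odot\iota_Vd\theta$, where $\odot$ is the symmetric product. So, where $\chi=1$,
\begin{align*}
\Omega_i&=2e^{2\phi\circ\Phi}\theta\odot\iota_Vd\theta+\ell^2\Lie_VA+\Lie_{V'}\tg+O_*((R\rho)^{-1}),\\
\Theta_i&=2\theta\odot\iota_{\partial_{y_i}}d\theta+\Lie_{\partial_{y_i}}A+\Lie_{V'}g_N .
\end{align*}
Now use $V=\partial_{y_i}+O_*(o(1)+\rho/R)$, $\beta\lesssim\rho/R$ and (\ref{compare}). Where $\chi\neq1$, both $\Omega_i$ and $\chi\Theta_i$ are $O_*(R^{-2})$. Finally, the $L^2$ bounds follow since the volume form is comparable to $\rho^2d\rho$ and $\rho\lesssim R$.
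\end{proof}

\subsection{Ricci-de Turck flow}\label{deT}
For $h$ on $M$, define $c_i=\int\langle h,Z_i\rangle$ and $u_a=\int\langle h,\chi\psi_a\rangle$ using the metrics $g_{N_j}$. We look for $g=\tg(t,\xi(t))+h$ solving
\begin{equation}\label{system}
\partial_tg=-2\Ric(g)+\Lie_{W+Y}g,\qquad Y=Y_0-\sum_ic_iY_i,\qquad\frac{d\xi_i}{dt}=-\frac{c_i}{R},
\end{equation}
where $W$ is the de Turck vector field of $g$ relative to $\tg$. Any solution becomes a solution of (\ref{RF}) after pulling back by the flow of $-(W+Y)$.

The system (\ref{system}) is strictly parabolic, and is coupled to an ODE through the bounded functionals $c_i$. The usual contraction argument gives short-time existence, uniqueness and continuous dependence on the data. Invariance is preserved. By Shi's formula \cite{Shi},
\begin{equation}\label{heq}
\partial_th=Lh-\sum_ic_i\Omega_i+E+\mathcal N(h)+\Lie_Yh,
\end{equation}
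where, for $|h|$ small,
\[
\mathcal N(h)=(g^{pq}-\tg^{pq})\nabla_p\nabla_qh+O(|\nabla h|^2+|\Rm||h|^2).
\]

\subsection{Estimates at a fixed time}\label{est}
The quantity dissipated along the flow will be
\[
D^2=\|Lh\|^2+|c|^2+\tau^{-1}\|h\|_H^2 .
\]
By (\ref{compare}), for $h'$ supported in $\{d\leq2d_0\}$,
\begin{equation}\label{forms}
|Q(h,h')-\ell^{-2}Q_N(h,h')|\lesssim\|h\|_H\,\big\|\beta(|\nabla h'|+\rho^{-1}|h'|)\big\| .
\end{equation}
Take $h'=\chi\Theta_i$ and $h'=\chi\psi_a$. The derivatives of $\chi$ contribute $O(R^{-3/2}\|h\|_H)$, so
\begin{equation}\label{pair}
Q(h,\chi\Theta_i)=o(1)D,\qquad Q(h,\chi\psi_a)=-\ell^{-2}\lambda_au_a+O(R^{-1}\|h\|_H),\qquad|u|\lesssim D .
\end{equation}

We also need the modes of the collapsed region. Invariant tensors on $X\times S^1$, and on $P$ by means of $\theta$, are sections of $S^2(T^*X\oplus\R)$. They split into types $w=0,1,2$, according to the number of factors of $T^*X$. The Lichnerowicz Laplacian of $g_X+\theta_0^2$ preserves types. Let $e_\alpha$ be an orthonormal eigenbasis, with types $w_\alpha$ and eigenvalues $-\Lambda_\alpha\to-\infty$. Define
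\[
\tilde e_\alpha=R^{w_\alpha-3/2}\zeta e_\alpha=O_*(R^{-3/2}),\qquad
v_\alpha=R^{-1}\int\langle h,\tilde e_\alpha\rangle_{\bar g}\,dV_{\bar g},\qquad
\nu_\alpha=\frac{1-2w_\alpha+\kappa\Lambda_\alpha}{4}.
\]
For each fixed $\alpha$ and $\alpha'$, it follows from (\ref{compare}) and $d\theta=O_*(\rho^{-2})$ that $|v_\alpha|\lesssim\|h\|_H$ and
\begin{equation}\label{modes}
\begin{gathered}
\int\langle\tilde e_\alpha,\tilde e_{\alpha'}\rangle=\delta_{\alpha\alpha'}+o(1),\qquad\int|\tilde e_\alpha||\chi\Theta_i|\lesssim R^{-1/2},\\
\big\|\rho(L+\Lambda_\alpha R^{-2})\tilde e_\alpha\big\|=o(1)R^{-1}.
\end{gathered}
\end{equation}
For a finite set $I$ of indices, write $v=(v_\alpha)_{\alpha\in I}$.

\begin{lemma}\label{coerM}
Given $\eta\in(0,1]$ and $\Gamma\geq1$, there are a finite set $I$ and $C>0$ such that for large $T$,
\begin{align}
\|h\|_H^2&\leq C\big(Q(h)+\eta|c|^2+C|u|^2+C|v|^2\big),\label{coer1}\\
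\Gamma\tau^{-1}\|h\|_H^2&\leq\|Lh\|^2+|c|^2+C\tau^{-1}|v|^2.\label{coer2}
\end{align}
\end{lemma}

\begin{proof}
Choose invariant cut-offs with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for $d\leq d_1$ and $\chi_1=0$ for $d\geq2d_1$. On the support of $\chi_1$ we have $\beta\lesssim d_1$. So for a small fixed $d_1$, (\ref{forms}) shows that Lemma \ref{coerN} holds for $\chi_1h$ with $Q$ in place of $Q_N$. Here $c(\chi_1h)=c$, and the unstable coefficients of $\chi_1h$ are $u+o(1)\|h\|_H$. On the support of $\chi_2$, both $|\Rm|$ and $\rho^{-2}$ are $O(\tau^{-1})$. Also $Q(h)=Q(\chi_1h)+Q(\chi_2h)+O(\tau^{-1}\|h\|^2)$. Adding up,
\begin{equation}\label{coer0}
\|h\|_H^2\leq C\big(Q(h)+\eta|c|^2+C|u|^2+C\tau^{-1}\|h\|^2\big).
\end{equation}

Multiply the type $w$ part of $\zeta h^0$ by $R^{1/2-w}$. The resulting section over $(X,g_X)$ has Fourier coefficients $v_\alpha$, has $L^2$ norm comparable to $R^{-1}\|\zeta h^0\|$, and has $H^1$ norm $O(\|h\|_H)$. By (\ref{poinc}), $\|h-\zeta h^0\|\lesssim\|h\|_H$. So for every $s>0$ there is a finite $I$ such that for large $T$,
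\begin{equation}\label{rellich}
\tau^{-1}\|h\|^2\leq s^2\|h\|_H^2+C|v|^2 .
\end{equation}
For small $s$ this proves (\ref{coer1}).

Next insert $Q(h)\leq s\tau\|Lh\|^2+s^{-1}\tau^{-1}\|h\|^2$, the bound $|u|\lesssim D$ and (\ref{rellich}) into (\ref{coer0}). For $s<1$ we obtain
\[
\|h\|_H^2\leq C(s\tau+1)(\|Lh\|^2+|c|^2)+C(s+\tau^{-1})\|h\|_H^2+Cs^{-1}|v|^2,
\]
with $C$ independent of $s$. Taking $s$ small and then $T$ large gives (\ref{coer2}).
\end{proof}

The next lemma is the key to the nonlinear estimate. It is a version, on $M$, of the inequality $\|f\|_\infty^2\lesssim\|\nabla f\|\|\Delta f\|$ on $\R^3$. Let $|h|_*$ be the supremum of the $L^2$ norms of $h$ over unit balls.

\begin{lemma}\label{interp}
We have $|h|_*\lesssim\|h\|_H$ and $|h|_*^2\lesssim\|h\|_HD$.
\end{lemma}

\begin{proof}
The splitting $h=h^0+h^\perp$ is orthogonal and commutes with $L$. Both $c$ and $u$ vanish on $h^\perp$. So (\ref{poinc}) and (\ref{coer0}) give $\|h^\perp\|\lesssim\|h^\perp\|_H\lesssim\|Lh\|$, which proves the lemma for $h^\perp$. We may therefore assume that $h$ is invariant.

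Fix a small constant $c_0$. Let $p$ be a point with $\rho(p)$ large, let $s\leq c_0\rho(p)$, and let $B_s$ be the part of $P$ over the ball of radius $s$ in $(X,R^2g_X)$ centred below $p$. There $L$ is an elliptic system in three variables, with coefficients controlled at scale $s$. The interior $H^2$ estimate and the embedding $H^2\subset C^0$ give
\begin{equation}\label{local}
|h(p)|\lesssim s^{1/2}\|Lh\|+s^{-3/2}\|h\|_{L^2(B_s)} .
\end{equation}
The Sobolev inequality on $B_{c_0\rho(p)}$ gives $\|h\|_{L^6(B_s)}\lesssim\|h\|_H$, and hence
\begin{equation}\label{sob}
s^{-3/2}\|h\|_{L^2(B_s)}\lesssim s^{-1/2}\|h\|_H .
\end{equation}
This proves the first inequality, which is trivial where $\rho$ is bounded.

Now let $1\leq s\leq c_1R$, where $c_1\ll c_0d_0$ is fixed, and put $\mathcal B=s^{1/2}D+s^{-1/2}\|h\|_H$. We claim that in each instanton region
\begin{equation}\label{claim}
s_0^{-3/2}\|h\|_{L^2(r\leq s_0)}\lesssim\mathcal B\qquad\text{for }4\leq s_0\leq d_0R .
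\end{equation}
The left side is $O(s_0^{-1/2}\|h\|_H)$, so we may assume $2s_0\leq s$.

Let $f$ be smooth, invariant and supported in $\{r\leq s_0\}$, with $\|f\|=s_0^{-3/2}$. Put $f'=f-\sum_i(\int\langle f,\Theta_i\rangle)Z_i$, which is orthogonal to the $\Theta_i$. By Proposition \ref{kernel} and the Fredholm alternative, there is an invariant $w\in H$ with $L_Nw=f'$ and
\[
\|w\|_H\lesssim\|\rho f'\|\lesssim s_0^{-1/2}.
\]
Lemma \ref{decay} gives $w=O_*(r^{-1})$ on $\{r\geq2s_0\}$. Let $w_s$ be $w$ cut off between $r=s$ and $r=2s$. Then
\[
\|w_s\|+\big\|\rho|\nabla w_s|\big\|\lesssim s^{1/2},\qquad Q_N(h,w_s)=-\int\langle h,f'\rangle+O(s^{-1/2}\|h\|_H).
\]
Since $\beta\lesssim\rho/R$, the error in (\ref{forms}) with $h'=w_s$ is $O(R^{-1}s^{1/2}\|h\|_H)=O(s^{-1/2}\|h\|_H)$. Also $|Q(h,w_s)|\lesssim s^{1/2}\|Lh\|$. Therefore $|\int\langle h,f\rangle|\lesssim\mathcal B+|c|\lesssim\mathcal B$, and (\ref{claim}) follows by duality.

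It follows that $|h|_*\lesssim\mathcal B$. Indeed, where $\rho$ is bounded this is (\ref{claim}). Where $c_0\rho\geq s$ it follows from (\ref{local}) and (\ref{sob}). Elsewhere use (\ref{local}) with radius $c_0\rho(p)$, and (\ref{claim}) with $s_0=2\rho(p)$.

Finally take $s=c_1\|h\|_H/D$, which is at most $c_1R$. If this number is less than $1$, the second inequality of the lemma follows from the first.
\end{proof}

\begin{lemma}\label{nonlin}
If $\|h\|_{C^1}$ is small, then for every $1\leq q<\infty$,
\[
\|\mathcal N(h)\|\leq C_q\big(\|h\|_\infty+\tau^{4/q}\|h\|_H+\tau^{-1/2}\big)D .
\]
\end{lemma}

\begin{proof}
Since $\rho^{-5}$ has bounded integral, $\|\rho^{-5/2}h\|\lesssim|h|_*$. So $\||\Rm|h\|$ and $\|\Delta h\|$ are both $O(D+|h|_*)$. Integration by parts gives
\begin{gather*}
\|\nabla^2h\|^2\lesssim\|\Delta h\|^2+\int|\Rm||\nabla h|^2+\||\Rm|h\|^2,\\
\int\rho^{-3}|\nabla h|^2\lesssim\|\Delta h\|^2+\|\rho^{-5/2}h\|^2,\qquad\|\nabla h\|_{L^4}^2\lesssim\|h\|_\infty\|\nabla^2h\| .
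\end{gather*}
Hence $\|\nabla^2h\|\lesssim D+|h|_*$, and $\|\mathcal N(h)\|\lesssim\|h\|_\infty(D+|h|_*)$.

On unit balls, the $H^2$ norm of $h$, and so its $L^q$ norm, is $O(D+|h|_*)$. Averaging $|h|$ over balls of radius $\tau^{-1}$ and using the Lipschitz bound,
\[
\|h\|_\infty\lesssim\tau^{4/q}(D+|h|_*)+\tau^{-1}.
\]
By Lemma \ref{interp}, $\|h\|_\infty|h|_*\lesssim\tau^{4/q}\|h\|_HD+\tau^{-1}\|h\|_H$. The last term is at most $\tau^{-1/2}D$.
\end{proof}

\subsection{$H^1$ bounds}\label{H1}
Fix $0<b<\min(\sigma,\frac15)$ with $\nu_\alpha+b\neq0$ for all $\alpha$, and set
\[
\epsilon(t)=T^{-1/5}(\tau/T)^{-b}\leq\tau^{-b}.
\]
Then
\begin{equation}\label{small}
\delta=o(1)\epsilon,\qquad\int_T^\infty\epsilon^{-2}\delta^2\,\frac{d\tau}\tau=o(1),\qquad\int_T^\infty\epsilon^2\,\frac{d\tau}\tau\lesssim T^{-2/5}.
\end{equation}
Let $I^+$ be the set of $\alpha$ with $(\nu_\alpha+b)/t>0$. It is finite, because $\kappa t<0$ and $\Lambda_\alpha\to\infty$. For a finite set $I\supset I^+$, write $v=(v^+,v^-)$ according to $I=I^+\cup(I\setminus I^+)$, and define
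\[
J=Q(h)+\eta|c|^2+K_-|v^-|^2-K_+|v^+|^2 .
\]
Note that $|J|\lesssim\|h\|_H^2$.

\begin{proposition}\label{lyap}
There are $\eta$, $I$ and $K_-$ such that the following holds for every $K_+\geq K_-$ and large $T$. If $J<0$ then $(u,v^+)\neq0$. Along any solution of (\ref{system}) satisfying
\begin{equation}\label{boot}
\|h\|_{C^1}+\|h\|_H\leq\epsilon^{1/2},\qquad|\xi|\leq T^{-1/10},
\end{equation}
we have
\begin{align}
\frac d{dt}(\epsilon^{-2}J)&\leq\epsilon^{-2}\Big(-\frac\eta4D^2+C\frac{\delta^2}\tau\Big),\label{mono}\\
\Big|\frac d{dt}\big(\epsilon^{-2}(|u|^2+|v|^2)\big)\Big|&\lesssim\epsilon^{-2}\Big(D^2+\frac{\delta^2}\tau\Big).\label{finite}
\end{align}
\end{proposition}

\begin{proof}
We have $\|\Lie_Yh\|\lesssim(|c|+\delta\tau^{-1/2})\|h\|_H=o(1)D$. By Lemma \ref{errors}, and Lemma \ref{nonlin} with $q>8/b$, equation (\ref{heq}) becomes
\begin{equation}\label{heq2}
\partial_th=Lh-\sum_ic_i\chi\Theta_i+F,\qquad\|F\|\leq o(1)D+C\delta\tau^{-1/2}.
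\end{equation}
We write $\mathcal E$ for any term bounded by $o(1)D^2+C\delta\tau^{-1/2}D$.

\emph{The terms $Q$ and $c$.} By (\ref{compare}), the total time derivative of $\tg$ is $O_*(\tau^{-1}+|c|/R)$. Also $|c|R^{-1}\|h\|_H^2\lesssim\|h\|_HD^2=\mathcal E$. Using (\ref{pair}),
\[
\frac{dQ}{dt}=-2\int\langle Lh,\partial_th\rangle+O(\tau^{-1}\|h\|_H^2)+\mathcal E=-2\|Lh\|^2+O(\tau^{-1}\|h\|_H^2)+\mathcal E .
\]
Pairing (\ref{heq2}) with $Z_i$ gives $c_i'=-c_i+O(\|Lh\|+\|F\|)$. So
\[
\frac{d}{dt}|c|^2\leq-|c|^2+C_Z\|Lh\|^2+\mathcal E
\]
for a constant $C_Z\geq1$. Take $\eta=1/C_Z$ and put $Q_\eta=Q+\eta|c|^2$. Then
\[
\epsilon^2\frac d{dt}(\epsilon^{-2}Q_\eta)\leq-\eta(\|Lh\|^2+|c|^2)+C_0\tau^{-1}\|h\|_H^2+\mathcal E,
\]
where $C_0$ does not depend on $I$. Choose $I\supset I^+$ by Lemma \ref{coerM} with $\Gamma=1+2C_0/\eta$. This yields
\begin{equation}\label{Qeta}
\epsilon^2\frac d{dt}(\epsilon^{-2}Q_\eta)\leq-\frac\eta2D^2+C_1\tau^{-1}|v|^2+\mathcal E .
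\end{equation}

\emph{The terms $v_\alpha$.} By definition, $v_\alpha=R^{1/2-w_\alpha}\int_P\zeta\langle h,e_\alpha\rangle$, with the integral taken for the fixed metric $g_X+\theta^2$. The cut-off and the identification of $P$ with $M$ depend on time only where $2\leq r\leq3$, and there at rate $O(\tau^{-1})$. Therefore
\[
v_\alpha'=\frac{1-2w_\alpha}{4t}v_\alpha+R^{-1}\int\langle\partial_th,\tilde e_\alpha\rangle_{\bar g}\,dV_{\bar g}+o(1)R^{-1}D .
\]
By (\ref{compare}) and (\ref{modes}), the term $Lh$ in (\ref{heq2}) contributes $-\Lambda_\alpha R^{-2}v_\alpha+o(1)R^{-1}D$, and the terms $c_i\chi\Theta_i$ contribute $o(1)R^{-1}D$. Since $-R^{-2}=\kappa/4t$,
\[
v_\alpha'=\frac{\nu_\alpha}{t}v_\alpha+R^{-1}O\big(o(1)D+\delta\tau^{-1/2}\big).
\]
As $R^{-1}|v_\alpha|\lesssim D$, we obtain
\begin{equation}\label{veq}
\epsilon^2\frac d{dt}(\epsilon^{-2}v_\alpha^2)=\frac{2(\nu_\alpha+b)}{t}v_\alpha^2+\mathcal E .
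\end{equation}

With the signs chosen in $J$, the first term on the right of (\ref{veq}) contributes negatively for every $\alpha\in I$. So if $2K_-\min_I|\nu_\alpha+b|\geq C_1$, these terms absorb $C_1\tau^{-1}|v|^2$ in (\ref{Qeta}). Young's inequality applied to $\mathcal E$ then gives (\ref{mono}).

By (\ref{heq2}) and the decay of $\psi_a$, we have $|u'|\lesssim D+\delta\tau^{-1/2}$. Together with $|u|\lesssim D$ and (\ref{veq}), this proves (\ref{finite}). Finally, for $K_-$ large, (\ref{coer1}) shows that $J\geq0$ whenever $u=0$ and $v^+=0$.
\end{proof}

\subsection{$C^l$ bounds}\label{Cl}
We solve (\ref{system}) on an interval $[t_0,t_1)$. In the immortal case this is $[T,\infty)$. In the ancient case it is $[t_0,-T)$, with $t_0<-T$ arbitrary.

\begin{proposition}\label{apriori}
Fix $A_0$ and $K_+$, and let $T$ be large. Suppose that $h(t_0)$ is smooth and
\begin{equation}\label{initial}
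\xi(t_0)=0,\qquad\|h(t_0)\|_{C^3}+\|h(t_0)\|_H\leq A_0\epsilon(t_0).
\end{equation}
As long as $J\geq-\epsilon^2$, the solution continues to exist and satisfies
\[
\|h\|_{C^1}+\|h\|_H\lesssim\epsilon,\qquad\int_{t_0}^t|\xi'|\lesssim T^{-1/5},\qquad\|h\|_{C^l}\leq C_l\,\epsilon\ \text{ for }t\geq t_0+1 .
\]
The constants do not depend on $t_0$. If $J=-\epsilon^2$ at such a time, then $\frac d{dt}(\epsilon^{-2}J)<0$ there.
\end{proposition}

\begin{proof}
Consider an interval starting at $t_0$ on which $J\geq-\epsilon^2$ and (\ref{boot}) holds. Integrating (\ref{mono}) and using (\ref{small}) gives $J\lesssim\epsilon^2$ and $\int\epsilon^{-2}D^2\,dt\lesssim1$. Then (\ref{finite}) gives $|u|+|v|\lesssim\epsilon$, and (\ref{coer1}) gives $\|h\|_H\lesssim\epsilon$. By Cauchy--Schwarz,
\[
\int|\xi'|\,dt\lesssim\Big(\int\epsilon^{-2}D^2\,dt\Big)^{1/2}\Big(\int\epsilon^2\tau^{-1}dt\Big)^{1/2}\lesssim T^{-1/5}.
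\]

By (\ref{boot}), we may regard (\ref{heq}) as a linear system for $h$. Its principal part $g^{pq}\nabla_p\nabla_q$ is scalar and uniformly close to the Laplacian of $\tg$, and its other coefficients are bounded. The source $E-\sum c_i\Omega_i$ is $O(\epsilon)$, as are its spatial derivatives. Moreover $|h|_*\lesssim\epsilon$ by Lemma \ref{interp}. Apply the parabolic $W^{2,1}_q$ estimates with $q>6$ on unit cylinders, using (\ref{initial}) for cylinders meeting $t=t_0$. This gives $\|h\|_{C^1}\lesssim\epsilon$. Differentiating in space and repeating gives the higher estimates at later times.

For large $T$ these bounds improve (\ref{boot}) strictly. So (\ref{boot}) persists, and the solution can be continued. If $J=-\epsilon^2$ then $\|h\|_H\gtrsim\epsilon$, so $D^2\gtrsim\epsilon^2/\tau$. Since $\delta=o(1)\epsilon$, the right side of (\ref{mono}) is negative.
\end{proof}

\begin{lemma}\label{shoot}
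Consider a continuous family of outer flows and initial data satisfying (\ref{initial}), parametrised by a closed ball $\mathbb B$ whose dimension is the number of components of $(u,v^+)$. Suppose that on $\partial\mathbb B$, at time $t_0$, we have $J\leq-\epsilon^2$ and the map $(u,v^+)$ has non-zero degree about the origin. Then some member of the family satisfies $J>-\epsilon^2$ on all of $[t_0,t_1)$.
\end{lemma}

\begin{proof}
Otherwise every member has a first time in $[t_0,t_1)$ at which $J\leq-\epsilon^2$. By the last statement of Proposition \ref{apriori}, this time depends continuously on the parameter. It equals $t_0$ on $\partial\mathbb B$. Evaluating $(u,v^+)$ at this time gives a continuous map on $\mathbb B$, which omits the origin by Proposition \ref{lyap}. Its restriction to $\partial\mathbb B$ must then have degree zero, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{glue}}\label{pfglue}
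Take the outer flow $G=g_X$, $\phi=0$, with $\sigma=\frac14$. Then $\ell=1$. Consider the invariant initial data
\[
h(t_0)=\sum_as_a\chi\psi_a+\sum_{\alpha\in I^+}z_\alpha R\,\tilde e_\alpha,\qquad\sum_a\lambda_as_a^2+|z|^2\leq2\epsilon(t_0)^2 .
\]
They satisfy (\ref{initial}) with a fixed $A_0$, and have $c=0$. Up to errors $o(1)\epsilon$, we have $u=s$, $v^+=z$ and $v^-=0$. By (\ref{pair}),
\[
J\leq-\sum_a\lambda_as_a^2+(C-K_+)|z|^2+o(1)\epsilon^2,
\]
with $C$ independent of $K_+$. Choose $K_+\geq\max(K_-,C+1)$, and then $T$ large. Lemma \ref{shoot} now gives a solution on $[t_0,t_1)$ which obeys the bounds of Proposition \ref{apriori}.

If $\kappa=-1$, this solution is immortal. If $\kappa=1$, let $t_0\to-\infty$. The bounds are uniform in $t_0$, and the equations convert them into bounds on time derivatives. By the Arzel\`a--Ascoli theorem, a subsequence converges to a solution on $(-\infty,-T)$ with the same bounds.

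In both cases we have a Ricci flow which, after pulling back by diffeomorphisms, satisfies
\[
\|g(t)-\tg(t,\xi(t))\|_{C^l}\leq C_l|t|^{-b}
\]
for all $l$ and all large $|t|$. It remains to check i)--iii) for $\tg$.

Where $\rho$ stays bounded we have $\beta\to0$, so (\ref{compare}) gives ii). Where $\rho\to\infty$, the base curvature, $d\theta$ and $\tg-\hat g$ tend to zero with all derivatives, while the fibre length converges. This gives iii). The regions $\{r\leq R^{1/2}\}$ have diameter $O(R^{1/2})$. Outside them $\tg=(1+O(R^{-1/2}))\hat g$, and $\hat g$ has bounded fibres over a base isometric to $R^2G$. This gives i). \qed

\subsection{Proof of Theorem \ref{stable}}
Now $\kappa=-1$, there are no unstable modes $u_a$, and $h$ need not be invariant. The modes $v^+$ are still present. They include the length of the circle, and may include modes of $X$ which decay very slowly. We deal with them by keeping the initial metric fixed and varying the outer flow.

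On a closed hyperbolic three-manifold, a traceless symmetric tensor $e$ satisfies Koiso's identity \cite{Koi}
\[
\|\nabla e\|^2=3\|e\|^2+\|\mathrm{div}\,e\|^2+\tfrac12\|d^\nabla e\|^2,
\]
and the Lichnerowicz Laplacian $L_X$ acts on it as $\Delta+6$. On pure trace tensors $L_X=\Delta$. So the modes of type $2$ have $\Lambda_\alpha\geq-3$, that is $\nu_\alpha\leq0$, with equality only if $e_\alpha$ is divergence-free. The modes of type $1$ have $\Lambda_\alpha\geq0$, so $\nu_\alpha\leq-\frac14$. Hence for all small $b$ the set $I^+$ is the same, and consists of modes of type $0$ and divergence-free modes of type $2$.

For small $z\in\R^{I^+}$, consider the Ricci flow $R^2G+e^{2\phi}\theta_0^2$ on $X\times S^1$ with
\[
G(T)+e^{2\phi(T)}\theta_0^2=g_X+\theta_0^2+\sum_{\alpha\in I^+}z_\alpha e_\alpha .
\]
Use the time $s=\frac14\log(t/T)$. Up to diffeomorphisms generated by $\nabla\phi$ and the de Turck field $W$ of $G$ relative to $g_X$, the equations are
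\[
\partial_sG=-2\Ric(G)-4G+2\,d\phi^2+\Lie_WG,\qquad\partial_s\phi=\Delta_G\phi+W(\phi).
\]
This system is autonomous, strictly parabolic, and unchanged by adding a constant to $\phi$. Its linearisation at $(g_X,0)$ is $(L_X-4,\Delta)$. We have $L_X-4\leq-1$, and $\Delta$ is strictly negative on functions modulo constants. The principle of linearised stability \cite[Chapter 9]{Lun} and parabolic regularity therefore give global solutions, with
\[
\|G-g_X\|_{C^l}+\|d\phi\|_{C^l}\leq C_l|z|e^{-4\sigma s}
\]
for some $\sigma\in(0,\frac14]$ depending only on $X$. Stability results of this kind are due to Knopf \cite{Kno}.

The generating vector fields decay at the same rate. Undoing the diffeomorphisms, we obtain an outer flow for each $|z|\leq T^{-1/4}$, depending continuously on $z$. Along it, $G$ converges to a pull-back of $g_X$ and $\phi$ converges to a constant. Fix this $\sigma$ and a small $b$ as in Subsection \ref{H1}. Let $\tg_z$ denote the corresponding approximate solution at $t=T$, $\xi=0$.

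At $t=T$, the diffeomorphism $\Phi$ depends smoothly on $z$ and is the identity for $z=0$. So for a vector field $V_z$ on $X$, linear in $z$,
\[
\tg_z-\tg_0=R^{3/2}\sum_{\alpha\in I^+}z_\alpha\tilde e_\alpha+\zeta R^2\Lie_{V_z}g_X+O_*(|z|^2+|z|\rho^{-1}).
\]
The tensor $\Lie_{V_z}g_X$ is orthogonal to every mode in $I^+$, since those of type $2$ are divergence-free.

Let $\mathbb B=\{|z|\leq R^{-1/2}\epsilon(T)\}$, and let $g_0$ be any smooth metric on $M$ with
\begin{equation}\label{open}
\|g_0-\tg_0\|_{C^3}+\|g_0-\tg_0\|_H<T^{-1}.
\end{equation}
For fixed $T$ this is a $C^3$-open condition. For $z\in\mathbb B$ take the initial datum $h_z=g_0-\tg_z$. It satisfies (\ref{initial}) with $A_0$ independent of $T$ and $K_+$, and
\[
v^+(h_z)=-R^{1/2}z+o(1)\epsilon(T).
\]
So $v^+$ has degree $\pm1$ on $\partial\mathbb B$. There we also have $J\leq(C-\frac12K_+)\epsilon^2$, with $C$ independent of $K_+$. Choose $K_+$ large, and then $T$.

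Lemma \ref{shoot} gives a $z$ for which the solution of (\ref{system}) is immortal and obeys the bounds of Proposition \ref{apriori}. Its initial metric is $\tg_z+h_z=g_0$. Up to diffeomorphisms it is therefore the Ricci flow starting at $g_0$. All the $\ell_j$ converge to the same constant $\ell_\infty$, and the last paragraph of Subsection \ref{pfglue} applies. After parabolic rescaling by $\ell_\infty^{-2}$, the flow satisfies i)--iii). \qed

\subsection{Proof of Corollary \ref{top}}
Take $X=S^3$. A single Schwarzschild instanton gives $M=(B^3\times S^1)\cup(S^2\times B^2)=S^4$.

Let $M_l$ be the manifold obtained from $l+1$ copies of Taub-NUT of each charge. Then $M_0=S^4$, with the suspended Hopf action. The manifold $M_{l+1}$ is obtained by removing a neighbourhood of a free orbit from each of $M_l$ and $S^4$, and gluing the boundaries. This is surgery on a circle in $M_l$. By induction $M_l$ is simply connected, so the surgery is a connected sum with an $S^2$-bundle over $S^2$. The complement of finitely many points in $M_{l+1}$ is a circle bundle over a parallelisable manifold, so $M_{l+1}$ is spin. Hence $M_l=\#l(S^2\times S^2)$.

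Replacing a Taub-NUT by a Taub-Bolt of the same charge is a connected sum with $\CP^2$ or $\overline{\CP}{}^2$, according to the sign of the charge. Make $p'$ replacements of one sign and $q'$ of the other, where $p',q'\leq l+1$ and $p'+q'\geq1$. The result is $(l+p')\CP^2\#(l+q')\overline{\CP}{}^2$. If $q<p\leq2q+1$, take $(l,p',q')=(q,p-q,0)$. The case $p<q$ is symmetric. If $p=q$, take $(l,p',q')=(q-1,1,1)$. Now apply Theorem \ref{glue}. \qed

\end{document}
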